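\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The general Dvoretzky problem]{The general Dvoretzky problem: a sharp capacity criterion for random coverings of finite VC dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the second-moment method for random coverings by sets
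from any family of finite Vapnik--Chervonenkis dimension. Let $H(x,y)$ be the
expected number of random sets containing both $x$ and $y$, and suppose that
$N$ sets of the family cut the target into $O(N^d)$ cells. For a Poisson
covering, the probability that a Borel target is not covered is at least its
capacity for the kernel $\e^H$, and at most a constant times its capacity for
$\e^H(1+H)^{-d}\log^{-2}(2+H)$. The same upper bound holds for independent
sequences of sets. The target and the laws are arbitrary, and no metric,
convexity, or invariance is assumed. In particular, two-point overlaps
determine the critical intensity of every such covering. The exponent $d$
cannot be lowered, even on a compact group, and no estimate of this kind holds
for a family of infinite VC dimension. The proof uses no spatial decomposition.
It rests on an exponential moment bound for the law of an uncovered point,
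obtained by counting the cells of a random arrangement.
\end{abstract}

\maketitle

\section{Introduction}

When do independent random sets cover a given target, and can the answer be
read from the probabilities that two points are covered together? Dvoretzky
asked the first question for arcs on the circle \cite{Dvoretzky}. Billard's
second-moment method \cite{Billard,KahaneBook} gives a necessary condition for
covering that involves only pairs of points. Shepp proved that this condition
is sufficient on the circle \cite{Shepp}, and Kahane extended it to a capacity
criterion for compact subsets \cite{Kahane1990}.

The second-moment method applies to any random sets, but its converse has been
proved one geometry at a time. It is known for homothetic simplexes
\cite{Kahane1990}, for trees \cite{Lyons}, and for intervals whose centers have
an arbitrary law \cite{AM}. Zhou recently proved it for covering a whole torus
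by Euclidean balls with uniform centers \cite{Zhou}. These proofs use an order
or a nested family of cells adapted to the covering sets. Earlier sufficient
conditions for metric spaces and tori are due to Hoffmann-J\o rgensen
\cite{HJ} and El H\'elou \cite{ElHelou}. For balls in $\R^D$ with an arbitrary
law of centers, Anttila and Myllyoja found the critical exponent for
polynomially decreasing radii and left general radii open \cite{AM}.

We prove a converse under a single combinatorial hypothesis: $N$ sets of the
family cut the target $K$ into $O(N^d)$ cells. This holds for some $d$ exactly
when the family has finite Vapnik--Chervonenkis (VC) dimension. It holds with
$d=D$ for semialgebraic subsets of $\R^D$ of bounded complexity. Examples are
balls, ellipsoids and boxes of any orientation and eccentricity, annuli, curved
tubes, and hyperbolic crosses.

Let $H(x,y)$ be the expected number of random sets containing both $x$ and $y$.
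For a Poisson covering we obtain
\begin{equation}\label{eq:intro}
 \Capa_{\exp}(K)
 \le \Pp(K\text{ is not covered})
 \le C\,\Capa_{k_d}(K),
 \qquad
 k_d(h):=\frac{\e^h}{(1+h)^d\log^2(2+h)},
\end{equation}
where $\Capa_k$ is the capacity for the kernel $k(H(x,y))$. The constant
depends only on the bound for the number of cells. The laws may be singular and
may change from one set to the next, and the sets need not be open, connected,
or small.

The two kernels in \eqref{eq:intro} have the same exponential rate. Hence the
critical intensity is exactly the one predicted by the second moment. We also
obtain a formula for the dimension of the uncovered set, and a version of the
Anttila--Myllyoja criterion in every dimension. For a nonconvex example, if
$(X_n,Y_n)$ are independent uniform points of $\T^2$, then almost surely
\begin{equation}\label{eq:littlewood}
 \sup_{(x,y)\in\T^2}\ \liminf_{n\to\infty}\
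 n\log n\,\|X_n-x\|\,\|Y_n-y\|=\frac1{4\log2}.
\end{equation}

Estimate \eqref{eq:intro} is not an exact criterion. It leaves a polynomial
window undecided, so it does not recover the borderline cases of the exact
theorems quoted above. We show that the window is real. The exponent $d$ cannot
be lowered, and the Shepp--Kahane criterion is false for some
translation-invariant coverings of finite VC dimension. We also show that the
hypothesis is necessary. In every family of infinite VC dimension, the second
moment can misjudge the covering intensity by an arbitrarily large factor.

The difficulty in the upper bound is that there are no scales on which to run a
recursion. Instead we select an uncovered point and test the capacity with its
law $\mu$. Write $A_y$ for the collection of sets containing $y$, and $\nu$ for
the intensity measure. For every collection $A$ of finite intensity, we prove
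\begin{equation}\label{eq:intro-count}
 \int\e^{\nu(A\cap A_y)}\,\mu(\mathrm dy)
 \le\Ee\,\#\{\text{cells cut out by the random sets that belong to }A\}.
\end{equation}
For $A=A_x$, the left side is the potential of $\mu$ at $x$. In Dvoretzky's
problem, however, $A_x$ has infinite intensity. We therefore order the sets by
their $\mu$-measure, which takes the place of the radius. Repeated use of
\eqref{eq:intro-count} shows that, for a typical $x$, the sets through $x$ with
$\mu$-measure above $\e^{-j}$ have intensity $O(j)$. The remaining sets
contribute little.

Several ingredients have precedents. Testing a capacity with a hitting
distribution is classical \cite{FS,BPP}. Measurable selection of an uncovered
point is used in \cite{AM}. Inequality \eqref{eq:intro-count} is an
exponential-moment form of the $\varepsilon$-net theorem \cite{VC,HW}, and its
proof resembles the encoding arguments of \cite{ALWZ,ParkPham}. Bounded VC
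dimension has also been used recently for sunflowers and thresholds of finite
set systems \cite{BBDFP,GWXZ,Shangguan}. The lower bound in \eqref{eq:intro} is
the argument of Billard and Kahane, which we include for completeness.

Section~\ref{sec:model} defines the models and states the results.
Sections~\ref{sec:count} and~\ref{sec:localization} bound the potential of
$\mu$. Section~\ref{sec:lower} gives the lower bound, and
Section~\ref{sec:proof} combines the two. The applications and the optimality
examples occupy the last two sections. An appendix treats measurability.

\section{Model and main result}\label{sec:model}

Let $K$ and $\Omega$ be standard Borel spaces, let $\nu$ be a $\sigma$-finite
measure on $\Omega$, and let $\Gamma\subseteq\Omega\times K$ be Borel. Put
\[
 g_v:=\{x:(v,x)\in\Gamma\},\qquad
 A_x:=\{v:(v,x)\in\Gamma\},\qquad
 H(x,y):=\nu(A_x\cap A_y).
\]
Thus $K$ is the target and $\Omega$ labels the covering sets. We treat two
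models for the random collection $\Pi$ of labels.
\begin{itemize}
\item[(P)] $\Pi$ is a Poisson process of intensity $\nu$. We fix a partition
$\Omega=\bigsqcup_{n\ge1}\Omega_n$ into Borel sets of finite measure.
\item[(I)] $\Omega=\bigsqcup_{n\ge1}\Omega_n$, each $\nu_n:=\nu|_{\Omega_n}$ is
a probability measure, and $\Pi=\{\xi_n:n\ge1\}$ with independent
$\xi_n\sim\nu_n$.
\end{itemize}
Model (I) is Dvoretzky's. In it we write
\[
 G_n:=g_{\xi_n},\qquad q_n(x):=\Pp(x\in G_n),\qquad\text{so that}\quad
 H(x,y)=\sum_{n\ge1}\Pp(x,y\in G_n).
\]
In both models, set
\[
 R:=K\setminus\bigcup_{v\in\Pi}g_v,\qquad p:=\Pp(R\ne\varnothing).
\]
For a Borel function $k:[0,\infty)\to(0,\infty)$, extended by
$k(\infty):=\infty$, define
\[
 \Capa_k(K):=\sup_{\mu}
 \Bigl(\iint k(H(x,y))\,\mu(\mathrm dx)\,\mu(\mathrm dy)\Bigr)^{-1}.
\]
The supremum is over Borel probability measures on $K$, and
$\sup\varnothing:=0$.

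For a finite list $F=(v_1,\ldots,v_N)$, the \emph{pattern} of $x\in K$ is
$\{i:x\in g_{v_i}\}$. Let $\Delta(F)$ be the number of distinct patterns, that
is, the number of cells. Our hypothesis is that, for some $a,d\ge1$,
\begin{equation}\label{eq:cells}
 \Delta(v_1,\ldots,v_N)\le a(N+1)^d
 \qquad\text{for every finite list.}\tag{$\mathrm C_d$}
\end{equation}
By the \emph{VC dimension} we mean the largest $N$ for which some list of
length $N$ has $2^N$ patterns. If it is at most $d$, the Sauer--Shelah lemma
gives
\begin{equation}\label{eq:sauer}
 \Delta(v_1,\ldots,v_N)\le\sum_{i\le d}\binom Ni\le(N+1)^d;
\end{equation}
see \cite[Chapter~10]{Matousek}. Conversely, \eqref{eq:cells} implies finite VC
dimension. Moreover, $N$ polynomials of bounded degree on $\R^D$ have $O(N^D)$
sign patterns \cite[Section~6.2]{Matousek}. Hence $(\mathrm C_D)$ holds for
subsets of $\R^D$ defined by boundedly many polynomial inequalities of bounded
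degree.

Until Section~\ref{sec:applications}, the letter $C$ denotes a constant that
depends only on $a$ and $d$. The function $k_d$ is the one in \eqref{eq:intro}.

\begin{theorem}[Main criterion]\label{thm:main}
Assume \eqref{eq:cells}. In both models,
\[
 p\le C\,\Capa_{k_d}(K).
\]
In model \textup{(P)}, $p\ge\Capa_{\exp}(K)$. In model \textup{(I)},
$p\ge\e^{-2V}\Capa_{\exp}(K)$, provided that $q_n(x)\le\frac12$ and
$\sum_nq_n(x)^2\le V$ for all $n$ and $x$.
\end{theorem}

When the intensity through each point is bounded, there is a version with no
hypothesis on the sets and with explicit dependence on the dimension.

\begin{theorem}[Bounded intensity]\label{thm:bounded}
In model \textup{(P)}, suppose that $H(x,x)\le L<\infty$ for all $x$. Then
\[
 \Capa_{\exp}(K)\le p\le
 \Capa_{\exp}(K)\,\sup_{x\in K}\Ee\,\Delta(\Pi\cap A_x).
\]
If the VC dimension is at most $d$, the last factor is at most
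$\sum_{i\le d}L^i/i!$.
\end{theorem}

Here $p$ is also the probability that the sample $\Pi$ misses one of the ranges
$A_x$. Theorem~\ref{thm:bounded} therefore estimates the failure probability of
a random net from both sides, for each individual range space and measure.

\begin{theorem}[Optimality]\label{thm:optimal}
Let $d\ge1$ be an integer.
\begin{enumerate}
\item For every $L>0$, the factor $\sum_{i\le d}L^i/i!$ in
Theorem~\ref{thm:bounded} cannot be replaced by a smaller number.
\item There is a translation-invariant Poisson covering of a compact abelian
group $K$ that satisfies \eqref{eq:cells} and has $p>0$, although $K$ has zero
capacity for $\e^H(1+H)^{-\alpha}$ whenever $0\le\alpha<d$.
\item Let $\mathcal G$ be any family of sets of infinite VC dimension, and let
$\delta>0$. There are a finite target $K$ and a Poisson covering by members of
$\mathcal G$ such that $p\ge1-\delta$, while the capacity of $K$ for
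$\e^{\delta H}$ is at most $\delta$.
\end{enumerate}
\end{theorem}

The upper bound in Theorem~\ref{thm:main} follows the chain
\[
\begin{aligned}
 p>0
 &\overset{\text{Lemma \ref{lem:count}}}{\Longrightarrow}
 \text{exponential moments for the law $\mu$ of an uncovered point}\\
 &\overset{\text{Lemma \ref{lem:linear}}}{\Longrightarrow}
 \text{linear growth of the intensity at each level of $\mu$-measure}\\
 &\overset{\text{Proposition \ref{prop:potential}}}{\Longrightarrow}
 \text{bounded $k_d$-potential on half of the mass of $\mu$}.
\end{aligned}
\]

\section{An exponential moment bound for uncovered points}\label{sec:count}

This section proves \eqref{eq:intro-count}. If deleting a subfamily of the
sample uncovers a point that lies in all the deleted sets, then that subfamily
is the pattern of the point. The number of such subfamilies is therefore at
most the number of cells.

A \emph{selector} is a Borel function $\tau=\tau(\Pi,U)$ with values in
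$K\sqcup\{\dagger\}$ such that, for every configuration, $\tau\in R$ whenever
$\tau\ne\dagger$. Here $U$ is an auxiliary random variable independent of
$\Pi$. The \emph{law} of $\tau$ is the subprobability measure
\[
 \mu(B):=\Pp(\tau\in B),\qquad B\subseteq K\text{ Borel}.
\]
There is always a selector with $\mu(K)=p$; see Appendix~\ref{app}.

For Borel $A\subseteq\Omega$ with $\nu(A)<\infty$, define an almost surely
finite list $\Pi_A$ as follows. In model (P), it consists of the points of
$\Pi$ in $A$, with multiplicity. In model (I), it consists of the points in $A$
of $\Pi$ and of an independent copy of $\Pi$.

\begin{lemma}[Cell-counting bound]\label{lem:count}
Let $\mu$ be the law of a selector, and let $\nu(A)<\infty$. Then
\begin{equation}\label{eq:count}
 \int_K\e^{\nu(A\cap A_y)}\,\mu(\mathrm dy)\le\Ee\,\Delta(\Pi_A).
\end{equation}
Under \eqref{eq:cells}, it follows that
\begin{equation}\label{eq:count-poly}
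 \int_K\e^{\nu(A\cap A_y)}\,\mu(\mathrm dy)\le C\,(1+\nu(A))^d.
\end{equation}
\end{lemma}

\begin{proof}
By conditioning, we may fix $U$ and omit it from the notation.

\emph{Model \textup{(P)}.} Expand the exponential and apply the multivariate
Mecke equation \cite[Chapter~4]{LastPenrose}. With the convention that an empty
intersection is $K$,
\begin{align*}
 \int_K\e^{\nu(A\cap A_y)}\,\mu(\mathrm dy)
 &=\sum_{j\ge0}\frac1{j!}\int_{A^j}
   \Pp\bigl(\tau(\Pi)\in g_{v_1}\cap\cdots\cap g_{v_j}\bigr)\,
   \nu^{\otimes j}(\mathrm dv)\\
 &=\Ee\sum_{F\subseteq\Pi_A}
   \ind\Bigl\{\tau(\Pi-F)\in\bigcap_{v\in F}g_v\Bigr\}.
\end{align*}
The last sum runs over sublists of $\Pi_A$, and $\Pi-F$ is the configuration
with the entries of $F$ removed. Suppose that $F$ contributes, and put
$y=\tau(\Pi-F)$. Then $y$ lies in every set labelled by $F$. Since $\tau$ is a
selector, $y$ lies in no set labelled by $\Pi-F$. Thus $F$ is exactly the
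pattern of $y$ on $\Pi_A$. Distinct contributing sublists are distinct
patterns, which proves \eqref{eq:count}.

\emph{Model \textup{(I)}.} Take independent $\xi_n^i\sim\nu_n$ for $n\ge1$ and
$i\in\{0,1,2\}$, and form $\Pi_A$ from the variables with $i\le1$. For a
finitely supported sequence $\mathbf k=(k_n)$ with entries in $\{0,1,2\}$, put
\[
 \tau_{\mathbf k}:=\tau\bigl((\xi_n^{k_n})_{n\ge1}\bigr),\qquad
 B_{\mathbf k}:=\{\tau_{\mathbf k}\ne\dagger,\
 \xi_n^i\in A\cap A_{\tau_{\mathbf k}}\text{ whenever }i<k_n\}.
\]
The point $\tau_{\mathbf k}$ has law $\mu$ and is independent of the variables
$\xi_n^i$ with $i<k_n$. Write $t_n(y):=\nu_n(A\cap A_y)\in[0,1]$. Since
$1+t+t^2\ge\e^t$ on $[0,1]$,
\[
 \sum_{\mathbf k}\Pp(B_{\mathbf k})
 =\int_K\prod_{n\ge1}\bigl(1+t_n(y)+t_n(y)^2\bigr)\,\mu(\mathrm dy)
 \ge\int_K\e^{\nu(A\cap A_y)}\,\mu(\mathrm dy).
\]
On $B_{\mathbf k}$, the point $y=\tau_{\mathbf k}$ also satisfies
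$\xi_n^{k_n}\notin A_y$ for every $n$. Hence $k_n$ is the length of the longest
initial segment of $(\xi_n^0,\xi_n^1)$ contained in $A\cap A_y$. This length is
determined by the pattern of $y$ on $\Pi_A$. At most $\Delta(\Pi_A)$ of the
events $B_{\mathbf k}$ can therefore occur together, and \eqref{eq:count}
follows.

Finally, the length $N$ of $\Pi_A$ is Poisson or a sum of independent Bernoulli
variables. Its $j$th factorial moment is at most $(2\nu(A))^j$. With
$b=\lceil d\rceil$, H\"older's inequality gives
\[
 \Ee(N+1)^d\le\bigl(\Ee(N+1)^b\bigr)^{d/b}\le C(1+\nu(A))^d.
\]
This proves \eqref{eq:count-poly}.
\end{proof}

\section{Localization by the law of an uncovered point}\label{sec:localization}

We now remove the restriction to finite intensity. The only information used
about the selector is \eqref{eq:count-poly}. Assume \eqref{eq:cells} and $p>0$,
and let $\mu$ be the law of a selector with $\mu(K)=p$. Put
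\[
 w(v):=\mu(g_v),\qquad W_j:=\{v\in\Omega:w(v)>\e^{-j}\},\qquad j\ge1.
\]
By Tonelli's theorem, every Borel $A\subseteq\Omega$ satisfies
\begin{equation}\label{eq:tonelli}
 \int_K\nu(A\cap A_y)\,\mu(\mathrm dy)=\int_Aw\dd\nu.
\end{equation}

\begin{lemma}[Total intensity of a level]\label{lem:total}
For every $j\ge1$, $\nu(W_j)\le C\e^{2j}$.
\end{lemma}

\begin{proof}
Let $A\subseteq W_j$ have finite measure $L$. Put $Y:=\nu(A\cap A_\tau)$, with
$Y:=0$ when $\tau=\dagger$. By \eqref{eq:tonelli}, Jensen's inequality, and
\eqref{eq:count-poly},
\[
 \e^{-j}L\le\Ee Y\le\log\Ee\,\e^Y
 \le\log\bigl(1+C(1+L)^d\bigr)\le C\bigl(1+\sqrt L\bigr).
\]
Thus $L\le C\e^{2j}$. The lemma follows because $\nu$ is $\sigma$-finite.
\end{proof}

\begin{lemma}[Intensity through a typical point]\label{lem:linear}
Let $j_0:=\lceil\log(4/p)\rceil$. There is a constant $B=B(a,d)$ such that the
Borel set
\[
 K_0:=\{x\in K:\nu(A_x\cap W_j)\le Bj\text{ for every }j\ge j_0\}
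\]
satisfies $\mu(K_0)\ge p/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:total}, we may apply \eqref{eq:count-poly} with $A=W_j$.
Markov's inequality then gives
\[
 \mu\{x:\nu(A_x\cap W_j)>Bj\}\le C\e^{2dj}\e^{-Bj}\le\e^{-j},
 \qquad j\ge1,
\]
once $B$ is large enough. Consequently,
\[
 \mu(K\setminus K_0)\le\sum_{j\ge j_0}\e^{-j}\le2\e^{-j_0}\le p/2.\qedhere
\]
\end{proof}

\begin{proposition}[Potential estimate]\label{prop:potential}
Let $x\in K_0$. Then $H(x,y)<\infty$ for $\mu$-almost every $y$, and
\begin{equation}\label{eq:truncated}
 \int_{\{y:\,H(x,y)\le h\}}\e^{H(x,y)}\,\mu(\mathrm dy)\le C(1+h)^d,
 \qquad h\ge0.
\end{equation}
Consequently,
\begin{equation}\label{eq:potential}
 \int_Kk_d(H(x,y))\,\mu(\mathrm dy)\le C.
\end{equation}
\end{proposition}

\begin{proof}
For $j\ge j_0$, split the overlap as
\[
 H(x,y)=\nu\bigl((A_x\cap W_j)\cap A_y\bigr)+r_j(y),\qquad
 r_j(y):=\nu\bigl((A_x\setminus W_j)\cap A_y\bigr).
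\]
The first term is at most $Bj$. For the second, use \eqref{eq:tonelli}. Labels
with $w=0$ contribute nothing, and labels with $\e^{-i-1}<w\le\e^{-i}$ belong
to $W_{i+1}$. Hence
\begin{equation}\label{eq:remainder}
 \int_Kr_j\dd\mu=\int_{A_x\setminus W_j}w\dd\nu
 \le\sum_{i\ge j}\e^{-i}\,\nu(A_x\cap W_{i+1})
 \le B\sum_{i\ge j}(i+1)\e^{-i}\le Cj\e^{-j}.
\end{equation}
In particular, $H(x,\cdot)$ is finite $\mu$-almost everywhere.

If $h\le j_0$, the left side of \eqref{eq:truncated} is at most
$p\,\e^{j_0}\le4\e$. If $h>j_0$, take $j=\lceil2h\rceil$. On $\{r_j\le1\}$,
apply \eqref{eq:count-poly} with $A=A_x\cap W_j$. On $\{r_j>1\}$, bound the
integrand by $\e^h$ and apply Markov's inequality to \eqref{eq:remainder}. The
total is at most
\[
 \e\,C(1+Bj)^d+\e^h\,Cj\e^{-j}\le C(1+h)^d.
\]
This proves \eqref{eq:truncated}.

Finally, divide $K$ into the sets $\{2^i\le1+H(x,\cdot)<2^{i+1}\}$, $i\ge0$.
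By \eqref{eq:truncated},
\[
 \int_Kk_d(H(x,y))\,\mu(\mathrm dy)
 \le\sum_{i\ge0}\frac{C\,2^{(i+1)d}}{2^{id}\log^2(1+2^i)}\le C.\qedhere
\]
\end{proof}

\section{Finite energy implies noncovering}\label{sec:lower}

The lower bound needs no hypothesis on the number of cells. We use Kahane's
positive martingales \cite{Kahane1987}, in a form that does not require the
covering sets to be open.

\begin{proposition}[Second-moment bound]\label{prop:lower}
In model \textup{(P)}, $p\ge\Capa_{\exp}(K)$. In model \textup{(I)},
$p\ge\e^{-2V}\Capa_{\exp}(K)$ under the assumptions on $q_n$ in
Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Let $\mathcal F_N$ be generated by the points of $\Pi$ in
$\Omega_1\cup\cdots\cup\Omega_N$, and let $R_N$ be the set that they leave
uncovered. For each $x$,
\[
 Q_N(x):=\frac{\ind\{x\in R_N\}}{\Pp(x\in R_N)}
\]
is a martingale of mean one. Put $V:=0$ in model (P). We claim that
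\begin{equation}\label{eq:two-point}
 \Ee\,Q_N(x)Q_N(y)\le\e^{H(x,y)+2V}.
\end{equation}
In model (P), this is the Poisson void formula. In model (I), the left side is
a product over $n\le N$. Write $s=q_n(x)$, $t=q_n(y)$, and
$r=\Pp(x,y\in G_n)$, and suppose that $s\le t$. Since $r\le s\le\frac12$, the
$n$th factor is
\[
 1+\frac{r-st}{(1-s)(1-t)}\le1+\frac r{1-s}\le1+r+2rs\le\e^{r+s^2+t^2}.
\]
Taking the product proves \eqref{eq:two-point}.

Let $\mu$ be a probability measure on $K$ with
$I:=\iint\e^H\dd\mu\dd\mu<\infty$, and put $\mu_N:=Q_N\mu$. Give $K$ a compact
metric topology that generates its Borel sets. For continuous $f$, the
martingale $\mu_N(f)$ is bounded in $L^2$ by \eqref{eq:two-point}. Using a
countable dense family of such $f$, we obtain an almost sure weak limit
$\mu_\infty$, with
\[
 \Ee[\mu_\infty(f)\mid\mathcal F_N]=\mu_N(f),\qquad
 \Ee\,\mu_\infty(K)=1,\qquad
 \Ee\,\mu_\infty(K)^2\le\e^{2V}I.
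\]
By the first identity and the monotone class theorem, the measures
$\Pp(\mathrm d\omega)\mu_\infty(\mathrm dx)$ and
$\Pp(\mathrm d\omega)\mu_N(\mathrm dx)$ agree on
$\mathcal F_N\otimes\mathcal B(K)$. Thus
$\Ee\,\mu_\infty(K\setminus R_N)=\Ee\,\mu_N(K\setminus R_N)=0$ for every $N$,
so $\mu_\infty$ is almost surely carried by $R$. The Cauchy--Schwarz inequality
gives
\[
 p\ge\Pp(\mu_\infty(K)>0)\ge\e^{-2V}I^{-1}.\qedhere
\]
\end{proof}

\section{Proof of the main criterion}\label{sec:proof}

The lower bounds in both theorems are Proposition~\ref{prop:lower}. For the
upper bounds we may assume $p>0$. Let $\mu$ be the law of a selector with
$\mu(K)=p$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\mu_0:=\mu|_{K_0}/\mu(K_0)$. By \eqref{eq:potential} and
Lemma~\ref{lem:linear},
\[
 \iint k_d(H)\dd\mu_0\dd\mu_0\le\frac{C}{\mu(K_0)}\le\frac{2C}p.
\]
Hence $\Capa_{k_d}(K)\ge p/(2C)$.
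\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $M:=\sup_x\Ee\,\Delta(\Pi\cap A_x)$. Lemma~\ref{lem:count} with $A=A_x$
gives $\int\e^{H(x,y)}\mu(\mathrm dy)\le M$ for every $x$. The probability
measure $\mu/p$ therefore has energy at most $M/p$, which proves the upper
bound. If $N$ is Poisson with mean at most $L$, then $\Ee\binom Ni\le L^i/i!$.
The last assertion now follows from \eqref{eq:sauer}.
\end{proof}

\section{Application to covering thresholds and uncovered sets}
\label{sec:applications}

We first show that the polynomial factor has no effect on the critical
intensity. We then return to infinite coverings and to the size of the
uncovered set. Constants in this section may depend on the model.

\begin{corollary}[Critical intensity]\label{cor:critical}
Assume \eqref{eq:cells}, and let $p(\lambda)$ be the noncovering probability
for the Poisson process of intensity $\lambda\nu$. Then
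\[
 \sup\{\lambda>0:p(\lambda)>0\}
 =\sup\Bigl\{\lambda>0:\iint\e^{\lambda H}\dd\mu\dd\mu<\infty
 \text{ for some probability }\mu\text{ on }K\Bigr\}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\lambda\nu$, and use
$k_d(\lambda h)\ge c\,\e^{\lambda'h}$ for $0<\lambda'<\lambda$.
\end{proof}

Thus two coverings of finite VC dimension with the same overlap function have
the same critical intensity, whatever their shapes and higher correlations.

In model (I), put $E:=\limsup_nG_n$. The event $\{K\subseteq E\}$ has
probability zero or one, and it occurs exactly when every tail $(G_n)_{n\ge M}$
covers $K$. The overlap function $H_M$ of this tail satisfies
$H-M\le H_M\le H$. Therefore
\begin{equation}\label{eq:tail}
 k_d(H_M)\ge\e^{-M}k_d(H).
\end{equation}

\begin{corollary}[Random translates]\label{cor:group}
Let $K$ be a compact metrizable abelian group with Haar probability measure
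$m$. Let $g_1,g_2,\ldots$ be Borel sets whose translates together satisfy
\eqref{eq:cells}. Let $G_n=X_n+g_n$ with independent $X_n\sim m$, and put
$H(z):=\sum_nm(g_n\cap(g_n+z))$. Then
\[
 \int k_d(H)\dd m=\infty\ \Longrightarrow\ \Pp(E=K)=1,
 \qquad
 \int\e^H\dd m<\infty\ \Longrightarrow\ \Pp(E=K)=0.
\]
\end{corollary}

\begin{proof}
Suppose that the tail from $M$ has noncovering probability $p>0$, and let
$\tau$ be a selector of mass $p$ for it. For an independent $U\sim m$, the
point $\tau((X_n-U)_n)+U$ is again a selector, and its law is $pm$. By
\eqref{eq:potential} at any one point of $K_0$, we have
$p\int k_d(H_M)\dd m\le C$. Together with \eqref{eq:tail}, this proves the first
implication.

If $\int\e^H\dd m<\infty$, then $\sum_nm(g_n)^2=\int H\dd m<\infty$.
Proposition~\ref{prop:lower} applies to a tail and gives $\Pp(E=K)<1$.
\end{proof}

\begin{corollary}[Balls with arbitrary centers]\label{cor:balls}
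Let $X_n$ be independent with a common Borel law on $\R^D$, let
$r_n\downarrow0$, and let $G_n=B(X_n,r_n)$. For Borel $K\subseteq\R^D$, put
$K':=\{x\in K:\sum_nq_n(x)^2<\infty\}$. Then
\[
 \Capa_{k_D}(K')=0\ \Longrightarrow\ \Pp(K\subseteq E)=1,
 \qquad
 \Capa_{\exp}(K')>0\ \Longrightarrow\ \Pp(K\subseteq E)=0.
\]
\end{corollary}

\begin{proof}
Balls satisfy $(\mathrm C_D)$. We first show that every tail covers
$K\setminus K'$ almost surely. Otherwise the tail from some $M$ has a selector
on $K\setminus K'$ with law $\mu\ne0$. Taking
$A=\Omega_M\cup\cdots\cup\Omega_N$ in \eqref{eq:count-poly} gives
\[
 \int\exp\Bigl(\sum_{n=M}^Nq_n(y)\Bigr)\,\mu(\mathrm dy)\le CN^D.
\]
By Markov's inequality and Borel--Cantelli, $\mu$-almost every $y$ satisfies
$\sum_{n=M}^Nq_n(y)\le(D+2)\log N$ for all large $N$. Since $q_n(y)$ is
nonincreasing in $n$, we get $q_N(y)=O(N^{-1}\log N)$. Thus $y\in K'$, a
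contradiction. The first implication now follows from Theorem~\ref{thm:main}
and \eqref{eq:tail}, applied on $K'$.

For the second, take a measure of finite energy on $K'$. For large $M$, it
charges the set where $\sum_{n\ge M}q_n^2\le\frac14$. Apply
Proposition~\ref{prop:lower} to that set and that tail.
\end{proof}

Dimensions of inhomogeneous cutouts by balls were studied in \cite{OSW}. The
next formula allows any family of finite VC dimension. Its proof uses the
standard method of intersecting with an independent random set
\cite{Hawkes,Lyons}.

\begin{corollary}[Dimension of the uncovered set]\label{cor:dimension}
In model \textup{(P)}, let $K\subseteq\R^D$ be bounded and Borel. Assume
\eqref{eq:cells} and $H(x,y)\le C\log(2+|x-y|^{-1})$ for $x\ne y$. Then, with
$\dimH\varnothing:=0$,
\[
 \operatorname{ess\,sup}\dimH R
 =\sup\Bigl\{s>0:\iint\frac{\e^{H(x,y)}}{|x-y|^s}\dd\mu\dd\mu<\infty
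 \text{ for some probability }\mu\text{ on }K\Bigr\}.
\]
\end{corollary}

\begin{proof}
Let $\kappa_D$ be the volume of the unit ball. Let $R^s$ be the set left
uncovered by an independent Poisson process of balls $B(z,r)$, $0<r\le1$, of
intensity $s\kappa_D^{-1}r^{-D-1}\dd z\dd r$. Two balls of radius $r$ whose
centers are at distance $t\le r$ overlap in volume $\kappa_Dr^D(1+O(t/r))$, and
they are disjoint if $t>2r$. The overlap function of this process is therefore
\[
 H^s(x,y)=s\log^+|x-y|^{-1}+O(1).
\]
Use Theorem~\ref{thm:main} and the energy characterization of the dimension of
Borel sets \cite[Chapter~8]{Mattila}. For bounded Borel $S$, they give
\[
 \dimH S>s\ \Longrightarrow\ \Pp(S\cap R^s\ne\varnothing)>0
 \ \Longrightarrow\ \dimH S\ge s.
\]
By Fubini's theorem, $\dimH R$ is therefore measurable, and its essential
supremum is $\sup\{s>0:\Pp(R\cap R^s\ne\varnothing)>0\}$.

The superposition of the two processes satisfies $(\mathrm C_{d+D})$ and has
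overlap function $H+H^s$. For $0<s'<s$, the assumption on $H$ gives
\[
 c\,\e^H|x-y|^{-s'}\le k_{d+D}(H+H^s),\qquad
 \e^{H+H^s}\le C\,\e^H|x-y|^{-s}
 \qquad\text{on }K\times K.
\]
Applying Theorem~\ref{thm:main} to the superposition finishes the proof.
\end{proof}

\begin{proposition}[Hyperbolic crosses]\label{prop:cross}
Identity \eqref{eq:littlewood} holds almost surely.
\end{proposition}

\begin{proof}
Fix $c>0$. For $n\ge2$, put $\psi_n:=c/(n\log n)$ and
$g_n:=\{x\in\T^2:\|x_1\|\,\|x_2\|<\psi_n\}$. In a fundamental square, the
translates of these sets are semialgebraic of bounded complexity, so
$(\mathrm C_2)$ holds. It suffices to show that the torus is covered infinitely
often when $4c\log2>1$, and is not when $4c\log2<1$.

Write $\|z_i\|=\e^{-s_i}$, $S=s_1+s_2$, $\psi=\psi_n=\e^{-t}$, and
\[
 \Lambda(t):=\max\bigl\{0,\min\{t,s_1,s_2,S-t\}\bigr\},\qquad
 u_n(z):=m(g_n\cap(g_n+z)).
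\]
For fixed $M>0$, we have
\begin{equation}\label{eq:area}
 m\{x:\|x_1\|\,\|x_2\|<\psi,\ \|x_i\|\ge M\|z_i\|\text{ for }i=1,2\}
 =4\psi\bigl(\Lambda(t)+O_M(1)\bigr).
\end{equation}
Indeed, use the coordinates $\phi=\|x_1\|\,\|x_2\|$ and $\log\|x_1\|$ in each
quadrant. Their Jacobian is one. The section at $\phi$ has length
$\Lambda(\log(1/\phi))+O_M(1)$, and $\Lambda$ is $1$-Lipschitz.

If $\|x_i\|\ge M\|z_i\|$, then $\|x_i-z_i\|\le(1+1/M)\|x_i\|$. Thus
\eqref{eq:area}, with $\psi$ replaced by $(1+1/M)^{-2}\psi$, gives
\[
 u_n(z)\ge4(1+1/M)^{-2}\psi\bigl(\Lambda(t)-O_M(1)\bigr).
\]
For an upper bound, use \eqref{eq:area} with $M=\frac12$. A remaining point of
$g_n\cap(g_n+z)$ satisfies, up to symmetry, $\|x_1\|<\|z_1\|/2$. Then
$\|x_2-z_2\|<2\psi/\|z_1\|$, and such points have area at most $4\psi$. Hence
\[
 u_n(z)\le4\psi\bigl(\Lambda(t)+O(1)\bigr).
\]
If $\psi\le\e^{-S}/4$, the region in \eqref{eq:area} with $M=\frac12$ is empty,
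and the remaining points just considered also satisfy
$\|x_1\|<2\psi/\|z_2\|$. In that case $u_n(z)\le32\psi^2\e^S$, and these terms
have sum $O(1)$.

The indices with $\psi_n>\e^{-S}/4$ satisfy $\sum\psi_n=O(\log(2+S))$. With
$t_n=\log(1/\psi_n)$, we also have $\psi_n\sim c\,(t_{n+1}-t_n)/t_n$. Summing
over $n$, and then letting $M$ grow, we obtain uniformly as $S\to\infty$
\[
 H(z)=4c\int_0^\infty\frac{\Lambda(t)}t\dd t+o(S)
 =4c\,(S\log S-s_1\log s_1-s_2\log s_2)+o(S).
\]
The expression in parentheses is at most $S\log2$, with equality when
$s_1=s_2$. Haar measure becomes $4\e^{-S}\dd s_1\dd s_2$, and $H$ is bounded
when $S$ is bounded. Therefore $\int\e^H\dd m<\infty$ if $4c\log2<1$. If
$4c\log2>1$, the integral of $k_2(H)$ diverges on $\{|s_1-s_2|\le1\}$.
Corollary~\ref{cor:group} completes the proof.
\end{proof}

\section{Optimality of the criterion}\label{sec:optimality}

The first two examples use sets that cover everything except a small hole. The
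third uses a complete Venn diagram.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
(1) Let $K$ be the collection of $d$-element subsets of $\{1,\ldots,M\}$, where
$M\ge2d$. For $1\le v\le M$, put $g_v:=\{x\in K:v\notin x\}$ and
$\nu(\{v\}):=L/M$. The VC dimension is $d$, and $L(1-2d/M)\le H\le L$. Thus
$\Capa_{\exp}(K)\to\e^{-L}$ as $M\to\infty$. If $\Pi$ has at most $d$ points,
then some $x\in K$ contains all of them and is uncovered. Hence
$p\ge\e^{-L}\sum_{i\le d}L^i/i!$.

(2) Put
\[
 M_j:=2^{j^2},\qquad \pi_j:=(M_j\e^{-M_j})^d,\qquad
 Q_j:=\lceil2/\pi_{j+1}\rceil,\qquad
 K:=\prod_{j\ge1}\bigl(\Z_{M_j}^d\times\Z_{Q_j}\bigr).
\]
Write $x_j\in\Z_{M_j}^d$ for the first component of $x$ in the $j$th factor. A
cylinder of level $j$ fixes the first $j$ factors, and there are
$n_j:=\prod_{i\le j}M_i^dQ_i$ such cylinders. To each cylinder $c$ of level
$j-1$, attach the sets
\[
 g_{c,i,u}:=\{x\in c:x_{j,i}\ne u\},\qquad 1\le i\le d,\quad u\in\Z_{M_j},
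\]
each with intensity one. This system is translation invariant.

Consider a list of $N$ sets, of which $N_c$ are attached to $c$. The pattern of
$x$ is determined by the smallest cylinder $c\ni x$ with $N_c>0$, together with
the pattern of $x$ on the sets attached to that cylinder. For each $c$, the
latter takes at most $(N_c+1)^d\le(2N_c)^d$ values. Hence
$\Delta\le1+(2N)^d$, and \eqref{eq:cells} holds.

Call a cylinder $c$ of level $j-1$ \emph{successful} if, for each $i$, exactly
one point of $\Pi$ has the form $(c,i,u)$. These events are independent and
have probability $\pi_j$. A successful cylinder has $Q_j$ subcylinders of level
$j$ that avoid all sampled sets attached to it. Start from $K$, and continue
into these subcylinders after each success. Let $Z_j$ count the successful
cylinders of level $j-1$ reached in this way.

Given $Z_j$, the variable $Z_{j+1}$ is binomial with parameters $Q_jZ_j$ and
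$\pi_{j+1}$. The means $\sigma_j:=\Ee Z_j$ satisfy
\[
 \sigma_j=\pi_j\prod_{i<j}\pi_iQ_i,\qquad
 2\le\frac{\sigma_{j+1}}{\sigma_j}\le3,\qquad
 \frac{\Ee Z_{j+1}^2}{\sigma_{j+1}^2}
 \le\frac{\Ee Z_j^2}{\sigma_j^2}+\frac1{\sigma_{j+1}}.
\]
The normalized second moments are therefore bounded, so the process survives
with positive probability. By compactness, survival yields an uncovered point.
Thus $p>0$.

Two points in the same cylinder of level $j-1$ have overlap at least
\[
 h_j:=d\sum_{i<j}(M_i-1)+d(M_j-2)\le2dM_j.
\]
For any probability measure $\mu$, these pairs have $\mu\otimes\mu$-measure at
least $1/n_{j-1}$. The function $\e^h(1+h)^{-\alpha}$ is increasing for
$h\ge\alpha$. Hence, for large $j$, the energy of $\mu$ is at least
\[
 \frac{\e^{h_j}}{n_{j-1}(1+h_j)^\alpha}
 =\frac{\e^{-d(j+1)}M_j^d}{\sigma_j(1+h_j)^\alpha}
 \ge\e^{-O(j)}\,2^{(d-\alpha)j^2}.
\]
This tends to infinity when $\alpha<d$.

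(3) Choose $2M$ members of $\mathcal G$ with $2^{2M}$ patterns, and give each
of them intensity $\frac14$. Let $K$ contain one point for each pattern of size
$M$. The sample size is Poisson with mean $M/2$. When it is at most $M$, some
point of $K$ is uncovered. Thus $p\to1$ as $M\to\infty$.

Every probability measure $\mu$ on $K$ satisfies $\sum_v\mu(g_v)=M$. By
Cauchy--Schwarz,
\[
 \iint H\dd\mu\dd\mu=\frac14\sum_v\mu(g_v)^2\ge\frac M8.
\]
By Jensen's inequality, the capacity for $\e^{\delta H}$ is at most
$\e^{-\delta M/8}$. It remains to take $M$ large.
\end{proof}

\appendix

\section{Measurability and selection}\label{app}

A configuration is a sequence of labels in model (I), and a sequence of finite
counting measures on the sets $\Omega_n$ in model (P). In either case the
configurations form a standard Borel space $\mathbf N$. The set
\[
 \{(\omega,x)\in\mathbf N\times K:x\in R(\omega)\}
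\]
is Borel, because $(\omega,x)\mapsto\omega(A_x)$ is Borel. Its projection
$\{R\ne\varnothing\}$ is analytic, hence universally measurable. For the same
reason, $\Delta$ and the event $\{K\subseteq E\}$ are universally measurable.
All probabilities refer to the completed laws.

The Jankov--von Neumann theorem states that an analytic subset of a product of
standard Borel spaces has a section, defined on its projection, that is
measurable for the $\sigma$-field generated by the analytic sets
\cite[Theorem~18.1]{Kechris}. Applied to the set above, it gives a universally
measurable choice of a point of $R(\omega)$. This choice is Borel on some Borel
subset of $\{R\ne\varnothing\}$ of probability $p$. Setting $\tau:=\dagger$
outside that subset gives a selector whose law has mass $p$.

\end{document}
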